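\documentclass[oneside,12pt]{amsart}
\usepackage[a4paper,top=3cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage{amssymb,amsmath,mathrsfs,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bQ}{\overline{\mathbb{Q}}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shR}{\mathscr{R}}
\newcommand{\sep}{{\operatorname{sep}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\wo}[1]{\langle #1\rangle}

\begin{document}

\title[Smooth proper schemes over the integers]
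{Smooth proper schemes over the integers and crystalline representations of small weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By results of Abrashkin and Fontaine, the cohomology of a smooth proper scheme over the integers is of Tate type in degrees at most three. Assuming the Riemann Hypothesis for Dedekind zeta functions, we extend this to all degrees at most ten, and show that the only constituent in degree eleven is the Galois representation of Ramanujan's cusp form $\Delta$. The main step is unconditional. It concerns crystalline representations of the maximal pro-$2$ extension of $\QQ$ unramified outside two, and rests on computing the leading terms of the $(\varphi,\Gamma)$-module of its group algebra. The Riemann Hypothesis enters only through discriminant bounds for number fields.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

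The question which smooth proper schemes $X$ exist over the ring $\ZZ$ goes back to Grothendieck. The basic general restriction is due to Abrashkin \cite{Ab90} and Fontaine \cite{Fo93}: The Hodge numbers of $X_\CC$ satisfy $h^{p,q}=0$ whenever $p\neq q$ and $p+q\leq 3$. This rules out abelian varieties and K3 surfaces. It is also the starting point for Schr\"oer's theorem that there is no Enriques surface over the integers \cite{Sch23}, and for the study of further surfaces in \cite{BMP}. The phenomenon is sensitive to the ground ring, since K3 surfaces already exist over $\ZZ[\sqrt7]$, as shown in \cite{Sch25}.

One would like to know \emph{up to which degree the theorem of Abrashkin and Fontaine remains true, and what appears when it first fails}. There is a precise expectation. Write $\rho_{\Delta,\ell}$ for the $\ell$-adic representation attached to the cusp form $\Delta=\sum\tau(n)q^n$ of weight twelve. If the $L$-functions of $X$ have their conjectured analytic properties, or more strongly are automorphic, then the method of Mestre \cite{Me} and the classification of Chenevier and Lannes \cite{CL} show that the cohomology is of Tate type up to degree ten, and that only $\rho_{\Delta,\ell}$ can occur in degree eleven. See \cite{Ch} and \cite{Pay} for recent accounts. For the stacks of stable curves, the predictions in odd degrees up to eleven were confirmed by geometric methods \cite{BFP}, \cite{CLP}. For general $X$, however, not even the meromorphic continuation of the $L$-functions is known. Abrashkin treated degree four under the \emph{Generalized Riemann Hypothesis}, compare \cite{Ab14}. Here and throughout, GRH refers only to the Dedekind zeta functions of number fields. Our first main result establishes the entire prediction under this hypothesis:

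\begin{maintheorem}
(See Thm.\ \ref{tate} and \ref{eleven})
Assume GRH. Let $X$ be a smooth proper scheme over $\ZZ$, of arbitrary dimension, and $\ell$ be a prime.
\begin{enumerate}
\item For $i\leq 10$, the group $H^i(X_{\bQ},\QQ_\ell)$ vanishes if $i$ is odd, and is a sum of copies of $\QQ_\ell(-i/2)$ if $i$ is even. In particular $h^{p,q}=0$ for $p\neq q$ and $p+q\leq 10$.
\item The semisimplification of $H^{11}(X_{\bQ},\QQ_\ell)$ is a sum of copies of the dual of $\rho_{\Delta,\ell}$.
\end{enumerate}
\end{maintheorem}

So under GRH, the non-existence of K3 surfaces over $\ZZ$ extends to Calabi--Yau varieties of every dimension up to ten, and all smooth proper $\ZZ$-schemes of relative dimension at most ten have polynomial point counts (Corollary \ref{small dimension}). The dual of $\rho_{\Delta,\ell}$ does occur in $H^{11}$ of the smooth proper stack $\overline{\mathscr M}_{1,11}$.

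Abrashkin and Fontaine use Fontaine--Laffaille theory at a prime $p$ larger than the degree $i$, and meet number fields of root discriminant up to $p^{1+i/(p-1)}$. For $i\geq 6$ this always exceeds $44.76\ldots$, the limit of the discriminant bounds under GRH. We work with $p=2$ instead. The ramification then grows only logarithmically with the degree. The price is that Fontaine--Laffaille theory is unavailable, and that the residual representation no longer decides anything: Up to semisimplification, $\rho_{\Delta,2}$ is trivial modulo two. Our second main result overcomes this, and is unconditional:

\begin{maintheorem}
(See Thm.\ \ref{classification})
Consider the irreducible $\bQ_2$-representations of $\Gal(\bQ/\QQ)$, of any dimension, that have pro-$2$ image, are unramified outside two, and are crystalline at two with Hodge--Tate weights in $[0,11]$. Besides powers of the cyclotomic character and $\rho_{\Delta,2}$ there is at most one of them, and it has dimension two and weights $0$ and $11$.
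\end{maintheorem}

In particular, only characters occur for weights in $[0,10]$, and this range is optimal. The hypothetical extra representation would be excluded by the modularity theorem announced in \cite{OAI}, which we do not use.

The idea for Theorem B is to treat all representations at once, and to count dimensions. The relevant group algebra over $\FF_2$ is the completion of $\FF_2\langle x,y\rangle/(x^2)$, where $x$ and $y$ have weight one and two. We determine the leading terms of its $(\varphi,\Gamma)$-module. They impose linear relations on the matrix coefficients of any crystalline lattice modulo two, and these relations can be written down with rational functions attached to words in $x$ and $y$. It turns out that for weights in $[0,11]$ the matrix coefficients span a space of dimension at most $73$. Mixed Tate representations account for $63$ dimensions, and $\rho_{\Delta,2}$ for another four.

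The remaining step is the only place where GRH is needed:

\begin{maintheorem}
(See Thm.\ \ref{pro-2 image})
Assume GRH. Every $2$-adic representation of $\Gal(\bQ/\QQ)$ that is unramified outside two and crystalline at two, with Hodge--Tate weights in $[0,11]$, has pro-$2$ image.
\end{maintheorem}

Here we follow the strategy of Abrashkin, Fontaine and Schoof \cite{Sf}, and play a ramification bound against a discriminant bound, after enlarging the field by a known one. In our case the known field has degree at least $2^{14}$, and is again supplied by the universal $(\varphi,\Gamma)$-module.

\section{Galois modules of bounded height}
\label{heights}

In this section we isolate the property of crystalline lattices that will be used, and deduce a bound on ramification. All representations are continuous and finite-dimensional. The cyclotomic character $\chi$ has Hodge--Tate weight $+1$, and ``unramified outside two'' puts no condition on the infinite place.

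Let $G_{\QQ_2}$ be the absolute Galois group of $\QQ_2$, write $H$ for the kernel of $\chi$, and $\Gamma=\ZZ_2^\times$ for the quotient. Set
$$
\O=\FF_2[[t]]\qquad\text{and}\qquad E=\FF_2((t)).
$$
By the theory of the field of norms \cite{Wi}, the group $G_{\QQ_2}$ acts on $E^\sep$, with $H=\Gal(E^\sep/E)$ and $g(t)=(1+t)^{\chi(g)}-1$. Let $\varphi$ be the squaring map on $E^\sep$, and $v$ be the valuation with $v(t)=1$. For vectors and matrices, $v$ denotes the minimum over the entries. Let $c,\gamma\in\Gamma$ be the elements $-1$ and $5$. Then $c(t)=t/(1+t)$ and $\gamma(t)=t+t^4+t^5$, so
\begin{equation}\label{action}
(c-1)t^i\equiv it^{i+1}\bmod t^{i+2}\qquad\text{and}\qquad (\gamma-1)t^i\equiv it^{i+3}\bmod t^{i+4}.
\end{equation}

For an $\FF_2$-representation $M$ of $G_{\QQ_2}$ we have the \emph{$(\varphi,\Gamma)$-module} $D(M)=(M\otimes E^\sep)^H$. The functor $D$ is exact, and $D(M)\otimes_EE^\sep=M\otimes E^\sep$, see \cite{Fo90}.

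\begin{definition}\label{height}
We say that $M$ has \emph{height $\leq r$} if there is an $\O$-lattice $N\subset D(M)$ with
$$
t^rN\subset \O\cdot\varphi(N)\subset N,\qquad (c-1)N\subset tN,\qquad (\gamma-1)N\subset t^2N.
$$
\end{definition}

This property passes to direct sums. It also passes to duals, where one uses the lattice $t^rN^\vee$. The exponent two in the last condition will be important.

\begin{lemma}\label{wach}
Let $\Lambda$ be a stable $\ZZ_2$-lattice in a crystalline representation of $G_{\QQ_2}$ with Hodge--Tate weights in $[0,r]$. Then $\Lambda/2\Lambda$ has height $\leq r$.
\end{lemma}

\begin{proof}
Twisting by $\chi^{-r}$ does not change $\Lambda/2\Lambda$. After this twist, the $(\varphi,\Gamma)$-module of $\Lambda$ contains the \emph{Wach module} (\cite{Be}, Propositions II.1.1 and III.4.2; it is also obtained, for every prime, by evaluating the $F$-crystal of \cite{BS} on the $q$-de Rham prism). This is a free $\ZZ_2[[t]]$-lattice, stable under $\varphi$ and $\Gamma$, such that $\Gamma$ acts trivially modulo $t$ and the cokernel of the linearization of $\varphi$ is killed by $(t+2)^r$. Let $N$ be its reduction modulo two. Only the condition on $\gamma$ needs an argument. Modulo $t^2$, write $1+tC$ and $1+tU$ for the matrices of $c$ and $\gamma$ on the Wach module. The relation $c\gamma=\gamma c$ gives $C-U=U+5C$. Hence $U=-2C$ vanishes modulo two.
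\end{proof}

Let $M$ and $N$ be as in Definition \ref{height}. Choose bases for both, and let $Z$ be the matrix over $E^\sep$ whose columns are the coordinates of the basis vectors of $N$. Then $\varphi(Z)=ZP$, where $P$ and $t^rP^{-1}$ have entries in $\O$. This equation gives $2v(Z)\geq v(Z)$. The same reasoning applies to $\varphi(t^rZ^{-1})=t^rP^{-1}\cdot t^rZ^{-1}$, and we obtain
\begin{equation}\label{integral}
v(Z)\geq 0\qquad\text{and}\qquad v(Z^{-1})\geq -r.
\end{equation}

Ramification bounds for large weights were given by Caruso and Liu \cite{CaL}, and via Wach modules by \v Coupek \cite{Co}. We need a precise constant, so we include a proof. It borrows from Abbes and Saito \cite{AS} the idea of joining two points by a disc.

\begin{proposition}\label{ramification}
Suppose $M$ has height $\leq r$, with $8\leq r\leq 11$. Then the upper ramification groups $G_{\QQ_2}^u$ act trivially on $M$ for all $u>3+r/8$.
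\end{proposition}

\begin{proof}
The image of $G^u_{\QQ_2}$ in $\Gamma$ is $1+2^{\lceil u\rceil}\ZZ_2$. So the Herbrand function $\psi$ of the cyclotomic tower has slopes $1,2,4,8,16$ on the first five unit intervals, and $\psi(3+r/8)=2r-1$.

Fix $u>3+r/8$ and $g\in G^u_{\QQ_2}$. Let $E\subset L=k((\pi))$ be the Galois extension cut out by the action of $H$ on $M$, and $I$ be its inertia group. The entries of $Z$ lie in $k[[\pi]]$. The field of norms is compatible with ramification (\cite{Wi}, \S 3.3), so $g$ acts $k$-linearly on $L$, and its lower ramification number $i(g)=|I|\,v(g\pi-\pi)-1$ is at least $\psi_{L/E}(\psi(u))$. Consider the homomorphism
$$
\alpha:k[[\pi]]\longrightarrow k[z][[\pi]],\qquad \pi\longmapsto \pi+z(g\pi-\pi),
$$
and extend $v$ to the target, as a multiple of the $\pi$-adic valuation. Write $t=h(\pi)$ with $h\in k[[T]]$. By Weierstra\ss{} preparation, $h(T)-t$ is a unit times $\prod_{\sigma\in I}(T-\sigma\pi)$. With \cite{Se}, Chapter IV, \S3, Lemma 3 we get
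$$
m:=v(\alpha(t)-t)=\sum_{\sigma\in I}\min\{v(\pi-\sigma\pi),v(g\pi-\pi)\}=1+\psi_{L/E}^{-1}(i(g))>2r.
$$
Write $Y=\alpha(Z)-Z=\sum_{j\geq 1}Y_jz^j$. Squaring the entries gives
$$
\sum_{j\geq1}\varphi(Y_j)z^{2j}=YP+\alpha(Z)(\alpha(P)-P),
$$
and the last summand has valuation at least $m$. For odd $j$ this yields $v(Y_j)\geq m-r$. For even $j$ it yields $v(Y_j)\geq \min\{2v(Y_{j/2}),m\}-r$. By induction $v(Y_j)\geq m-r$ for all $j$. Setting $z=1$, we find $v(g(Z)-Z)>r$.

On the other hand, the image of $g$ in $\Gamma$ lies in the closed subgroup generated by $\gamma^8$, and $\gamma^8-1=(\gamma-1)^8$ maps $N$ into $t^{16}N$. If $\rho(g)$ denotes the matrix of $g$ on $M$, we thus have $v(\rho(g)g(Z)-Z)\geq 16>r$. Consequently $(\rho(g)-1)Z$ has valuation $>r$. By \eqref{integral}, the matrix $\rho(g)-1$ has positive valuation. Its entries lie in $\FF_2$, so it vanishes.
\end{proof}

\section{The universal $(\varphi,\Gamma)$-module}
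\label{universal}

Let $G$ be the Galois group of the maximal pro-$2$ extension of $\QQ$ that is unramified outside two. According to Mark\v saitis \cite{Ma}, it is the free pro-$2$ product
$$
G=\langle c\rangle\ast\langle\gamma\rangle=\ZZ/2\ZZ\ast\ZZ_2,
$$
where $c$ is a complex conjugation. Its Frattini quotient is $\Gal(\QQ(\zeta_8)/\QQ)$. Since surjective endomorphisms of $G$ are bijective, we may choose $\gamma$ with $\chi(\gamma)=5$. So the notation agrees with that of the previous section. We regard $G$-modules as $G_{\QQ_2}$-modules by restriction.

Set $x=c-1$ and $y=\gamma-1$. Then $\FF_2[[G]]$ is the completion of the graded algebra
$$
A=\FF_2\langle x,y\rangle/(x^2)=\bigoplus_{w\geq0}A_w,
$$
where $x$ has \emph{weight} one and $y$ has weight two. The words in $x,y$ without two adjacent letters $x$ form a basis. The Hilbert series is $(1+T)/(1-T^2-T^3)$, and
\begin{equation}\label{63}
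\sum_{w=0}^{11}\dim A_w=1+1+1+2+2+3+4+5+7+9+12+16=63.
\end{equation}

Fix some $d\geq 3$, and regard $B=A/A_{>d}$ as a $G$-module via left multiplication. The goal of this section is to describe $D(B)$ to leading order. For $z\in B\otimes E^\sep$, write $z_w$ for the component of weight $w$.

\begin{proposition}\label{normal form}
There is a unit $\Omega\in B\otimes E^\sep$ with $D(B)=\Omega\cdot(B\otimes E)$, and there are elements $\xi_w\in A_w$ for $3\leq w\leq d$, such that $\varphi(\Omega)=\Omega\Phi$ and $c(\Omega)=\Omega C$ and $\gamma(\Omega)=\Omega U$ with
\begin{align*}
\Phi&=1+\textstyle\sum_{w\geq3}t^{1-2w}(\xi_w+\ldots),\\
C&=1+x+\textstyle\sum_{w\geq3}t^{1-w}(\xi_w+\ldots),\\
U&=1+y+\textstyle\sum_{w\geq3}t^{2-w}(\xi_w+\ldots).
\end{align*}
Here the dots stand for elements of $A_w\otimes t\O$. Moreover $\xi_3=xy+yx$, and $\Omega=1+\sum_{w\geq3}\Omega_w$ with $v(\Omega_w)\geq -w$.
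\end{proposition}

\begin{proof}
On $A/A_{>2}$ the group $G$ acts through its Frattini quotient, so $H$ acts trivially. Lift the element $1\in D(A/A_{>2})$ to some $\Omega\in D(B)$. This is a unit, hence a basis of $D(B)$ as a right $B\otimes E$-module. The resulting $\Phi,C,U$ have the desired form in weights at most two. Since $\varphi,c,\gamma$ commute and $c^2=1$, we have
$$
Cc(\Phi)=\Phi\varphi(C),\quad U\gamma(\Phi)=\Phi\varphi(U),\quad Cc(C)=1,\quad Cc(U)=U\gamma(C).
$$
Let $w\geq3$, and suppose that $\Phi,C,U$ have the desired form in weights below $w$. Take the components of weight $w$ in the four equations, and estimate the products of components of smaller weight. This gives
\begin{align}
v\bigl((c-1)\Phi_w+(\varphi-1)C_w\bigr)&\geq 3-2w,\label{e1}\\
v\bigl((\gamma-1)\Phi_w+(\varphi-1)U_w\bigr)&\geq 5-2w,\label{e2}\\
v\bigl((c-1)C_w\bigr)&\geq 2-w,\label{e3}\\
v\bigl((c-1)U_w+(\gamma-1)C_w\bigr)&\geq 3-w.\label{e4}
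\end{align}
Replacing $\Omega$ by $\Omega(1+z)$ with $z\in A_w\otimes E$ changes $\Phi_w$ by $\varphi(z)-z$, and does not affect smaller weights. We may thus assume that $\Phi_w$ has no pole, or a pole of odd order.

Suppose that $v(\Phi_w)=-2j-1$ with $j\geq w$. In light of \eqref{action}, the inequalities \eqref{e1} and \eqref{e2} force $v(C_w)=-j$ and $v(U_w)=1-j$. If $j$ is odd, then $(c-1)C_w$ has valuation $1-j$, contradicting \eqref{e3}. If $j$ is even, then $(c-1)U_w$ has valuation $2-j$, whereas $(\gamma-1)C_w$ has valuation at least $3-j$. This contradicts \eqref{e4}.

Hence $v(\Phi_w)\geq 1-2w$. Let $\xi_w$ be the coefficient of $t^{1-2w}$. Now \eqref{e1} shows that $C_w=t^{1-w}(\xi_w+\ldots)$, and \eqref{e2} shows that $U_w=t^{2-w}(\xi_w+\ldots)$. This completes the induction.

In weight three, the fourth equation reads $(c-1)U_3+(\gamma-1)C_3=xy+yx$, and its constant term gives the value of $\xi_3$. Finally, $\varphi(\Omega_w)-\Omega_w=\sum_{j\geq3}\Omega_{w-j}\Phi_j$ yields $v(\Omega_w)\geq -w$ by induction.
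\end{proof}

Set $\xi=\sum\xi_w$, and let $\epsilon$ be the operator on $B$ that multiplies $A_w$ by $w\in\FF_2$. Fix an integer $s\geq0$, and consider the ring and the lattice
$$
\shR=\bigoplus_{w\leq d}A_w\otimes t^{-w}\O\qquad\text{and}\qquad N_s=t^s\Omega\shR\subset D(B).
$$
The \emph{symbol} of $z\in\shR$, and also of $t^s\Omega z\in N_s$, is the element $u=\sum u_w\in B$, where $u_w$ is the coefficient of $t^{-w}$ in $z_w$. This identifies the ring $\shR/t\shR$ with $B$.

On each module $D(M)=\varphi(D(M))\oplus t\varphi(D(M))$ we define four additive operators by
$$
\nabla_c=t^{-1}(c-1),\qquad\nabla_\gamma=t^{-2}(\gamma-1),\qquad t^sn=\varphi(\Psi_0n)+t\varphi(\Psi_1n).
$$
They are functorial in $M$. A lattice $N$ is stable under $\Psi_0$ and $\Psi_1$ if and only if $t^sN\subset\O\cdot\varphi(N)$.

\begin{lemma}\label{operators}
The lattice $N_s$ is stable under the four operators. If $n=t^s\Omega z\in N_s$ has symbol $u$, the following holds:
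\begin{enumerate}
\item The symbols of $\nabla_cn$ and $\nabla_\gamma n$ are $(s+\epsilon+x+\xi)u$ and $(y+\xi)u$.
\item If $z_0=1$, the symbols of $\Psi_0n$ and $\Psi_1\Psi_0n$ are $1$ and $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $(C-1)/t$ and $(U-1)/t^2$ lie in $\shR$, with symbols $x+\xi$ and $y+\xi$. Together with \eqref{action}, this gives the assertions on $\nabla_c$ and $\nabla_\gamma$.

Write $\Phi^{-1}z=\varphi(z')+t\varphi(z'')$. From $t^sn=\varphi(t^s\Omega)\Phi^{-1}z$ we get $\Psi_0n=t^s\Omega z'$ and $\Psi_1n=t^s\Omega z''$. The component $(\Phi^{-1}z)_w$ has valuation at least $-2w$, so $z',z''\in\shR$. Suppose $z_0=1$. For $w\geq1$ the valuation is then at least $1-2w$, and the coefficient of $t^{1-2w}$ is the component of weight $w$ in $u_1+\xi$. So $z'_0=1$, and the symbols of $z'$ and $z''$ are $1$ and $u_1+\xi$. Repeating this with $z'$ in place of $z$ gives (2).
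\end{proof}

\begin{corollary}\label{truncation}
For $r\geq 3$, the $G$-module $A/A_{>r}$ has height $\leq r$.
\end{corollary}

\begin{proof}
Take $d=s=r$. It remains to check $\varphi(N_r)\subset N_r$, in other words $t^r\Phi\varphi(z)\in\shR$ for all $z\in\shR$. The component of weight $w\leq r$ has valuation at least $r-2w\geq -w$.
\end{proof}

\section{Matrix coefficients and words}
\label{words}

Let $\shF$ be the vector space of all linear forms on $A$ of the shape $f(a)=\eta(am)$, where $M$ is a $G$-module of height $\leq 11$, with $m\in M$ and $\eta\in M^\vee$. The goal of this section is to establish:

\begin{theorem}\label{73}
We have $\dim\shF\leq 73$.
\end{theorem}

Each $f\in\shF$ vanishes in large weights. Let $F_s\subset A_s^\vee$ be the space of restrictions to $A_s$ of those $f\in\shF$ that vanish on $A_{>s}$. Then $\dim\shF=\sum\dim F_s$. The space $\shF$ is stable under left and right translation, so
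\begin{equation}\label{derivatives}
f\in F_s\quad\Longrightarrow\quad f(x\,\cdot\,),\,f(\,\cdot\,x)\in F_{s-1}\quad\text{and}\quad f(y\,\cdot\,),\,f(\,\cdot\,y)\in F_{s-2}.
\end{equation}
Passing to dual modules, we see that $\shF$ is also stable under the anti-automorphism $g\mapsto g^{-1}$. It fixes $x$ and sends $y$ to $y+y^2+\ldots$, so \emph{each $F_s$ is stable under reversal of words}.

We write $\wo{a_0a_1\ldots a_k}$ for the word $y^{a_0}xy^{a_1}\cdots xy^{a_k}$, and also for the corresponding member of the dual basis. All exponents occurring below are single digits. The \emph{type} of the word is the pair $(\min\{a_0,2\},\min\{a_k,2\})$. To each word $\omega$ we attach the rational function
$$
R(\omega)=[m,n]=\lambda^{-m}(\lambda+1)^{-n}\in\FF_2(\lambda),
$$
where $m$ and $n$ count the final segments of $\omega$ of even and of odd weight, including the empty word and $\omega$ itself. Explicitly,
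$$
m=(a_k+1)+(a_{k-2}+1)+\ldots\qquad\text{and}\qquad n=(a_{k-1}+1)+(a_{k-3}+1)+\ldots.
$$
Given $f\in A_s^\vee$, set $S_{ij}=\sum f(\omega)R(\omega)$, where the sum runs over the words of weight $s$ and type $(i,j)$.

\begin{proposition}\label{relations}
Let $f\in F_s$.
\begin{enumerate}
\item If $s\geq12$, then $S_{00}=S_{01}+S_{02}=S_{10}+S_{20}=S_{11}+S_{12}+S_{21}+S_{22}=0$.
\item If $s\geq13$, then $S_{ij}=0$ whenever $ij=0$, and $S_{11}=S_{12}=S_{21}=S_{22}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend $f$ by zero to the other weights. Choose $\tilde f(a)=\eta(am)$ in $\shF$ that vanishes on $A_{>s}$ and equals $f$ on $A_s$. Choose $d\geq s$ such that $A_{>d}$ annihilates the module $M$, and use the notation of the previous section. Set $k=s-11$. We proceed in three steps.

\medskip
\textbf{Step 1.} Let $N\subset D(M)$ be a lattice as in Definition \ref{height}, with $r=11$. Then $t^kN$ is stable under $\nabla_c,\nabla_\gamma,\Psi_0,\Psi_1$. The map $b\mapsto bm$ induces a map $D(B)\to D(M)$. Let $N'\subset N_s$ be the sublattice of elements with image in $t^kN$. It is stable under the four operators, and \eqref{integral} gives
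\begin{equation}\label{divisible}
v(\tilde f(n))\geq k\qquad\text{for all } n\in N',
\end{equation}
where $\tilde f$ is extended linearly to $B\otimes E^\sep$. Let $\Sigma\subset B$ be the space of symbols of elements in $N'$.

The image of $N'$ in $D(\FF_2)=E$ is $t^j\O$ for some $j\geq s$. Stability under $\Psi_0,\Psi_1$ means $s+j\geq 2j$, so $j=s$. Thus $N'$ contains an element $t^s\Omega z$ with $z_0=1$. By Lemma \ref{operators}, the space $\Sigma$ contains $1$ and $\xi$, and is stable under left multiplication by $y+\xi$ and under the operator
$$
\theta=\epsilon+x+y.
$$
Applying these to $1$, we see that $\Sigma$ also contains $y$ and $x$.

\medskip
\textbf{Step 2.} Let $n=t^s\Omega z\in N'$ have symbol $u$. Set $z'=\varphi(\Phi)\varphi^2(z)$. Then
$$
\tilde f(n)^4=\tilde f(\varphi^2n)=t^{4s}\tilde f(\Omega\Phi z').
$$
The element $z'$ involves only even powers of $t$, and
$$
z'_w\equiv t^{-4w}\bigl(u_w+t^2(\xi u)_w\bigr)\bmod t^{4-4w}.
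$$
By Proposition \ref{normal form} we have $\Omega\Phi=1+t^{-5}\xi_3+\delta$, with $v(\delta_w)>7-4w$ for all $w$. Since $\tilde f$ vanishes in weights above $s$, it follows that
$$
\tilde f(n)^4=t^{4s}\tilde f(z')+f(\xi_3u)\,t^7+(\text{an element of valuation}>7).
$$
Here $t^{4s}\tilde f(z')=f(u)+f(\xi u)t^2+\ldots$ is a power series in $t^2$. So \eqref{divisible} gives $f(u)=f(\xi u)=0$ if $k\geq1$, and in addition $f(\xi_3u)=0$ if $k\geq2$.

This holds for all $u\in\Sigma$. Applying $f$ to $(y+\xi)u\in\Sigma$ and then to $\theta u\in\Sigma$, we get $f(yu)=0$ and then $f(xu)=0$. The latter, with $\theta u$ in place of $u$, gives $f(xyu)=0$. If $k\geq2$, we also get $f(yxu)=0$, because $\xi_3=xy+yx$. Summing up, $f(\alpha\Sigma)=0$ for $\alpha\in\{1,x\}$, and also for $\alpha=yx$ provided $s\geq13$.

\medskip
\textbf{Step 3.} Take such an $\alpha$, and let $\beta\in\{1,x\}$. The resolvent
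$$
(\lambda+\theta)^{-1}=\sum_{j\geq0}\bigl((\lambda+\epsilon)^{-1}(x+y)\bigr)^j(\lambda+\epsilon)^{-1}
$$
preserves $\Sigma\otimes\FF_2(\lambda)$, so $f(\alpha(\lambda+\theta)^{-1}\beta)=0$. Expanding, we get a sum over the words $\omega=\alpha\omega'\beta$ of weight $s$. The coefficient of $f(\omega)$ is the product of the factors $(\lambda+\text{weight})^{-1}$ for the final segments from $\beta$ to $\omega'\beta$. It differs from $R(\omega)$ by a factor that depends only on $\alpha,\beta,s$. Hence $\sum f(\omega)R(\omega)=0$, where $\omega$ runs over the words that begin with $\alpha$ and end with $\beta$.

The four cases $\alpha,\beta\in\{1,x\}$ give (1). The two cases with $\alpha=yx$ give $S_{10}=0$ and $S_{11}=S_{12}$. Reversing a word changes $R$ by the substitution $\lambda\mapsto\lambda+s$, so we also have $S_{01}=0$ and $S_{11}=S_{21}$. Together with (1), this gives (2).
\end{proof}

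In light of \eqref{63}, the following completes the proof of Theorem \ref{73}.

\begin{proposition}
We have $\dim F_{12}\leq6$ and $\dim F_{13}\leq3$ and $\dim F_{14}\leq1$. Furthermore $F_s=0$ for $s\geq15$.
\end{proposition}

\begin{proof}
We repeatedly use that functions $[m,n]$ with pairwise different $m$ are linearly independent, as one sees from the poles at $\lambda=0$.

\medskip
\emph{Weight 12.} There are $21$ words. The four relations in Proposition \ref{relations} (1) involve disjoint sets of words. In the first relation, the words $\wo{050}$, $\wo{02110}$, $\wo{01210}$ have $m=2,4,5$. In the second, $\wo{041}$, $\wo{032}$, $\wo{023}$, $\wo{014}$ have $m=3,4,5,6$, and so do their reversals in the third. In the fourth, $\wo{131}$, $\wo{122}$, $\wo{113}$, $\wo{6}$ have $m=4,5,6,7$. We thus have at least $15$ independent conditions, and $\dim F_{12}\leq6$.

\medskip
\emph{Weight 13.} There are $28$ words. Seven have type $(1,0)$ or $(2,0)$, and are reversals of words in the following table, which lists all others.
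$$
\begin{array}{cll}
\toprule
\text{type}&\text{words}&R\\
\midrule
(0,0)&\wo{0140},\wo{0230},\wo{0320},\wo{0410},\wo{011110}&[3,6],[4,5],[5,4],[6,3],[5,5]\\
(0,1)&\wo{0131},\wo{0221},\wo{0311}&[4,5],[5,4],[6,3]\\
(0,2)&\wo{0122},\wo{0113},\wo{0212},\wo{06}&[5,4],[6,3],[6,3],[7,1]\\
(1,1)&\wo{1121},\wo{1211}&[4,5],[5,4]\\
(1,2)&\wo{1112},\wo{15}&[5,4],[6,2]\\
(2,1)&\wo{51},\wo{2111}&[2,6],[4,5]\\
(2,2)&\wo{42},\wo{33},\wo{24}&[3,5],[4,4],[5,3]\\
\bottomrule
\end{array}
$$
The values of $m$ in the rows $(1,2)$ and $(2,1)$ are all different, so $S_{12}=S_{21}$ forces both to vanish. Hence all $S_{ij}$ are zero. Using $[5,5]=[4,5]+[5,4]$, we find that $F_{13}$ lies in the span of
$$
\mu_1=\wo{0230}+\wo{0320}+\wo{011110},\quad \mu_2=\wo{0113}+\wo{0212},\quad \mu_3=\wo{3110}+\wo{2120}.
$$
In particular, all members of $F_{13}$ vanish on $\wo{0311}$ and $\wo{1211}$.

\medskip
\emph{Weight 14.} Let $f\in F_{14}$. From now on we use \eqref{derivatives} without further comment. The form $f(x\,\cdot\,)$ vanishes on words beginning with $x$, so it equals $a\mu_3$. The scalar $a=f(\wo{03110})$ is the value of $f(\,\cdot\,x)$ on $\wo{0311}$, hence zero. So $f$ vanishes on words beginning with $x$, and by reversal on words ending with $x$. Up to reversal, the remaining words are these:
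$$
\begin{array}{cll}
\toprule
\text{type}&\text{words}&R\\
\midrule
(1,1)&\wo{141},\wo{11111}&[4,5],[6,4]\\
(1,2)&\wo{132},\wo{123},\wo{114}&[5,4],[6,3],[7,2]\\
(2,2)&\wo{222},\wo{213},\wo{312},\wo{7}&[6,3],[7,2],[7,2],[8,0]\\
\bottomrule
\end{array}
$$
At $\lambda=1$, the function $S_{22}$ has a pole of order at most three, whereas a non-zero $S_{11}$ has a pole of order at least four. So again all $S_{ij}$ vanish, and $f$ is a multiple of $\nu=\wo{213}+\wo{312}$.

\medskip
\emph{Weight 15.} Let $f\in F_{15}$ and write $f(x\,\cdot\,)=a\nu$. Then $a=f(\wo{0312})$ is the value of $f(\,\cdot\,y)$ on $\wo{0311}$, hence zero. By reversal, $f$ also vanishes on words ending with $x$. Therefore $f(y\,\cdot\,)=b\mu_2$. Now $b=f(\wo{1212})$ is the value of $f(\,\cdot\,y)$ on $\wo{1211}$, hence zero. So $f=0$.

\medskip
\emph{Weights $s\geq16$.} For $f\in F_{16}$ we have $f(x\,\cdot\,)=0$ and $f(y\,\cdot\,)=a\nu$. Here $a=f(\wo{412})$ is the value of $f(\,\cdot\,y)\in F_{14}$ on $\wo{411}$, hence zero. So $F_{15}=F_{16}=0$, and the higher $F_s$ vanish by induction.
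\end{proof}

\section{Crystalline representations with pro-$2$ image}
\label{pro-2}

Call a $2$-adic representation of $G$ \emph{small} if its restriction to $G_{\QQ_2}$ is crystalline with Hodge--Tate weights in $[0,11]$. The representation $\rho_{\Delta,2}$ is an example. Indeed, it is absolutely irreducible, unramified outside two, and crystalline with weights $0$ and $11$ (see \cite{Sl}, \cite{Se73}). It factors over $G$ because $\tau(p)$ is even for all odd primes $p$. The goal of this section is the following unconditional result:

\begin{theorem}\label{classification}
Besides $1,\chi,\ldots,\chi^{11}$ and $\rho_{\Delta,2}$, there is at most one irreducible small representation of $G$ over $\bQ_2$. If it exists, it has dimension two and Hodge--Tate weights $0$ and $11$.
\end{theorem}

We first fill up most of the space $\shF$. The construction is modeled on the structure of mixed Tate motives over $\ZZ$ and their Galois representations \cite{DG}, \cite{HM}.

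\begin{lemma}\label{mixed tate}
There is a small $\QQ_2$-representation $V_0$ of dimension $63$ that is generated by a single vector, and whose constituents are powers of $\chi$.
\end{lemma}

\begin{proof}
Let $W=\bigoplus W_w$ be the free associative $\QQ_2$-algebra on generators $\sigma_3,\sigma_5,\sigma_7,\ldots$, where $\sigma_m$ has degree $m$. Take the free graded $W$-module on generators $e_0,\ldots,e_{11}$ of degrees $0,\ldots,11$, and let $V_0$ be its quotient by the part of degree $>11$. The Hilbert series of $W$ is $(1-T^2)/(1-T^2-T^3)$. Dividing by $1-T$ gives the Hilbert series of $A$, so $\dim V_0=63$ by \eqref{63}.

Let $\iota$ act in degree $i$ by $(-1)^i$, and set $\sigma=\sigma_3+\sigma_5+\ldots+\sigma_{11}$. Let $\gamma$ act in degree $i$ by $5^i$, and let $c$ act by $\exp(\sigma)\iota$. The latter is an involution, because $\iota\sigma\iota=-\sigma$. In a suitably scaled homogeneous basis, both operators are triangular with entries in $\ZZ_2$ and odd diagonal entries. So they lie in a pro-$2$ group, and define a representation of the free product $G$. The $\QQ_2$-algebra generated by the image contains the projections onto the homogeneous parts, hence also $\iota$ and $\sigma$ and each $\sigma_m$. Therefore $e_0+\ldots+e_{11}$ generates $V_0$.

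The part of degree $\geq i$ is a subrepresentation, and $G$ acts by $\chi^i$ on the graded piece of degree $i$. So $V_0$ is ordinary at two, and thus semistable \cite{PR}. The graded pieces correspond to the eigenspaces of Frobenius on $D_{\rm st}(V_0)$, and the monodromy operator connects only eigenspaces for consecutive degrees. It is therefore determined by the subquotients in two consecutive degrees. These are split, since $\sigma$ raises degrees by at least three. Hence $V_0$ is crystalline.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
A character of $G$ factors over $\Gal(\QQ(\mu_{2^\infty})/\QQ)$, which equals its inertia group at two. If crystalline, it is thus a power of $\chi$.

Let $V_1,\ldots,V_h$ be pairwise non-isomorphic irreducible small representations over $\bQ_2$, of dimensions $n_i\geq2$. Realize them over a finite extension of $\QQ_2$, and let $\Lambda$ be the image of $\ZZ_2[[G]]$ in the endomorphism ring of $V_0\oplus V_1\oplus\ldots\oplus V_h$. Under left multiplication, $\Lambda\otimes\QQ_2$ embeds into a sum of copies of the $V_i$, so it is small. By Lemma \ref{wach}, the module $\Lambda/2\Lambda$ has height $\leq11$. It is a quotient of $A$, so its dual embeds into $\shF$. Theorem \ref{73} gives $\operatorname{rank}(\Lambda)\leq73$.

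On the other hand, the image of $\Lambda\otimes\bQ_2$ acting on $V_0\otimes\bQ_2$ has dimension at least $63$, because $V_0$ is cyclic. For $i\geq 1$, its image on $V_i$ is the full matrix algebra. No two of these images have a simple module in common, so the Chinese Remainder Theorem applies. We conclude that
$$
n_1^2+\ldots+n_h^2\leq 73-63=10.
$$
We may take $V_1=\rho_{\Delta,2}$. Then $h\leq2$, and $n_2=2$ if $h=2$. If the weights of $V_2$ were not $0$ and $11$, one of the twists $V_2\otimes\chi^{\pm1}$ would be a third small irreducible representation of dimension two, which is impossible.
\end{proof}

\section{Number fields with bounded ramification at two}
\label{fields}

We now remove the assumption on the image:

\begin{theorem}\label{pro-2 image}
Assume GRH. Let $V$ be a representation of $\Gal(\bQ/\QQ)$ over a finite extension of $\QQ_2$ that is unramified outside two, and crystalline at two with Hodge--Tate weights in $[0,11]$. Then $V$ factors over $G$.
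\end{theorem}

The proof is given at the end of the section. Say that a finite Galois extension $\QQ\subset L$ is \emph{$r$-bounded} if it is unramified outside two, and $G_{\QQ_2}^u$ acts trivially on it for all $u>3+r/8$. This property passes to composite fields. The exponent of $2$ in the root discriminant is $\int_{-1}^\infty(1-1/|I^u|)\,du$, where the $I^u$ are the ramification groups of $L$ at a prime over two. So an $r$-bounded field of degree $n$ satisfies
\begin{equation}\label{discriminant}
\tfrac1n\log|d_L|<(4+r/8)\log2.
\end{equation}
Let $L_r$ be the field cut out by the $G$-module $A/A_{>r}$. For $8\leq r\leq 11$ it is $r$-bounded, by Proposition \ref{ramification} and Corollary \ref{truncation}.

\begin{lemma}\label{large fields}
The fields $L_8$, $L_{10}$, $L_{11}$ have degrees at least $2^9$, $2^{12}$, $2^{14}$.
\end{lemma}

\begin{proof}
Let $G_w\subset G$ be the subgroup of all $g$ such that $g-1$ has only terms of weight $\geq w$. Then $\Gal(L_r/\QQ)=G/G_{r+1}$, and the term of weight $w$ embeds $G_w/G_{w+1}$ into $A_w$. Forming commutators and squares in $G$, we see that the images contain all homogeneous elements obtained from $x$ and $y$ by brackets and squares. Set $s_0=x$ and $s_{j+1}=[s_j,y]$, and consider
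$$
x,\ y,\ s_1,\ y^2,\ s_2,\ s_1^2,\ s_3,\ y^4,\ [s_1,s_2];\qquad s_4,\ s_2^2,\ [s_1,s_3];\qquad s_5,\ [s_1^2,s_2].
$$
The weights in the three groups are at most $8$, $10$ and $11$. In the lexicographic order with $x>y$, the leading word of $s_j$ is $xy^j$. It follows that the fourteen elements are non-zero with pairwise different leading words, hence linearly independent.
\end{proof}

\begin{lemma}\label{degree}
Assume GRH. Let $L$ be an $r$-bounded field containing $L_r$, where $r=8$, $10$ or $11$. Then $[L:L_r]$ is less than $9$, $60$ or $2000$, respectively.
\end{lemma}

\begin{proof}
We use the explicit formula with Odlyzko's test function, see \cite{Po}. For $T>0$, let $F$ be the even function with $F(Tu)=(1-u)\cos(\pi u)+\sin(\pi u)/\pi$ for $0\leq u\leq1$, and $F(Tu)=0$ for $u\geq1$. It equals $2/T$ times the convolution square of the function $\cos(\pi x/T)$ on $[-T/2,T/2]$. So $F$ and its Fourier transform are non-negative. Under GRH, every number field $L$ of degree $n$ then satisfies
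$$
\frac1n\log|d_L|\geq\gamma_0+\log(8\pi)-\int_0^\infty\frac{1-F(x)}{2\sinh(x/2)}\,dx-\frac4n\int_0^\infty F(x)\cosh(x/2)\,dx,
$$
where $\gamma_0$ is Euler's constant. We have $\gamma_0+\log(8\pi)>3.8013$. The description as a convolution shows that the last term is $b(T)/n$, with
$$
b(T)=\frac{16\pi^2T\cosh^2(T/4)}{(\pi^2+T^2/4)^2}.
$$
The derivative of $1-F(Tu)$ with respect to $u$ is $\pi(1-u)\sin(\pi u)$ on the unit interval and zero afterwards. It is thus at most $\pi^2u(1-u/2)^2$, and
$$
1-F(Tu)\leq\pi^2(u^2/2-u^3/3+u^4/16)\qquad\text{for all } u\geq0.
$$
Since $\int_0^\infty x^j\,dx/(2\sinh(x/2))=j!\,(2^{j+1}-1)\zeta(j+1)$, the first integral is at most
$$
a(T)=\pi^2\left(\frac{7\zeta(3)}{T^2}-\frac{30\zeta(4)}{T^3}+\frac{93\zeta(5)}{2T^4}\right).
$$
Combining this with \eqref{discriminant}, we obtain the following table, in which the last four columns are upper bounds:
$$
\begin{array}{rrrrrr}
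\toprule
r&T&(4+r/8)\log2&a(T)&b(T)&n\\
\midrule
8&16&3.4658&0.2535&346&4300\\
10&24&3.6391&0.1225&6520&165\,000\\
11&34&3.7257&0.0641&364\,000&32\,000\,000\\
\bottomrule
\end{array}
$$
The assertion now follows from Lemma \ref{large fields}.
\end{proof}

\begin{proposition}\label{2-extension}
Assume GRH. For $r\in\{8,10,11\}$, the Galois group of every $r$-bounded field is a $2$-group.
\end{proposition}

\begin{proof}
We treat the three values in increasing order. Suppose $L$ is a counterexample. We may assume that it contains $L_r$. Let $K$ be the smallest normal subgroup of $\Gal(L/\QQ)$ whose quotient is a $2$-group. It is non-trivial, of order at most $[L:L_r]$. Choose a proper subgroup $K_0\subset K$ that is normal in $\Gal(L/\QQ)$ and maximal with this property. Then $J=K/K_0$ is a power of a simple group, and is not a $2$-group.

Suppose first that $J$ is non-abelian. By Lemma \ref{degree} we have $r=11$ and $|J|<2000$, so $J=\operatorname{PSL}_2(\FF_q)$ with $q\in\{5,7,8,9,11,13\}$. The automorphism group of $J$ acts on $\mathbb P^1(\FF_q)$, extending the transitive action of $J$. We thus obtain a number field of degree $6$, $8$, $9$, $10$, $12$ or $14$ that is unramified outside two and has non-solvable Galois closure. There are no such fields, by \cite{JR} in degree six, \cite{Le} in degree eight, and \cite{Jo} in degrees nine to fifteen.

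So $J=\FF_\ell^{\,e}$ with $\ell$ odd. By the Schur--Zassenhaus Theorem, $\Gal(L/\QQ)$ has a quotient $J\rtimes Q$, where the $2$-group $Q$ acts faithfully and irreducibly on $J$. Let $L'\subset L''$ be the subfields of $L$ with Galois groups $Q$ and $J\rtimes Q$. The prime two is totally ramified in $L'$, because otherwise some quadratic field would be unramified at all primes. The residue field is thus $\FF_2$. As $L'\subset L''$ is abelian of odd degree, it is unramified everywhere. In particular, $L'$ and $L''$ have the same ramification breaks over $\QQ$.

The irreducible constituents of $J\otimes\overline{\FF}_\ell$ are Galois conjugate, hence faithful. Since $\ell$ is odd, they lift to characteristic zero. So $Q$ has a faithful irreducible complex representation, of some dimension $e'\leq e$, which is a power of two. Lemma \ref{degree} gives $e'\leq1$, $2$ or $4$, according as $r=8$, $10$ or $11$. Let $u_0$ be the largest upper ramification break of $L'$, with $u_0=0$ if $Q$ is trivial. The Swan conductor of our representation is $e'u_0$, and this is an integer by Artin's theorem (\cite{Se}, Chapter VI, \S2).

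If $r=11$, the conditions $u_0\leq35/8$ and $4u_0\in\ZZ$ give $u_0\leq17/4$, so $L''$ is $10$-bounded. If $r=10$, the conditions $u_0\leq17/4$ and $2u_0\in\ZZ$ give $u_0\leq4$, so $L''$ is $8$-bounded. Both contradict the preceding case. If $r=8$, the field $L'$ is abelian with $u_0\leq4$, hence contained in $\QQ(\zeta_{32})$. Then $L''(\zeta_{32})$ is a non-trivial unramified abelian extension of $\QQ(\zeta_{32})$. But the latter has class number one (\cite{Wa}, Theorem 11.1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{pro-2 image}]
Choose a stable $\ZZ_2$-lattice $\Lambda\subset V$. By Lemma \ref{wach} and Proposition \ref{ramification}, the field cut out by $\Lambda/2\Lambda$ is $11$-bounded. Its Galois group is a $2$-group, according to Proposition \ref{2-extension}. Hence the image of the Galois group in $\operatorname{GL}(\Lambda)$ is a pro-$2$ group.
\end{proof}

Note that for weights in $[0,10]$, the results of \cite{JR}, \cite{Le}, \cite{Jo} are not needed.

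\section{Smooth proper schemes over the integers}
\label{schemes}

Let $X$ be a smooth proper scheme over $\ZZ$, and write $V^i_\ell$ for the dual of $H^i(X_{\bQ},\QQ_\ell)$. This representation is unramified outside $\ell$. By the comparison theorem \cite{Fa}, \cite{Ts} it is crystalline at $\ell$, and has the Hodge--Tate weight $p$ with multiplicity $h^{p,i-p}$. By Deligne \cite{De}, it is pure of weight $i$, and the characteristic polynomials of the Frobenius elements are rational and independent of $\ell$.

\begin{theorem}\label{tate}
Assume GRH. Suppose that $i\leq10$, or more generally that $h^{p,q}=0$ whenever $p+q=i$ and $|p-q|>10$. Then $H^i(X_{\bQ},\QQ_\ell)$ vanishes if $i$ is odd, and is a sum of copies of $\QQ_\ell(-i/2)$ if $i$ is even.
\end{theorem}

\begin{proof}
Some Tate twist of $V^i_2$ has weights in $[0,10]$. By Theorems \ref{pro-2 image} and \ref{classification}, all constituents of $V^i_2\otimes\bQ_2$ are powers $\chi^j$, and purity forces $2j=i$. This settles the case of odd degree, and shows $h^{p,q}=0$ for $p+q=i$ and $p\neq q$. For even $i$ and arbitrary $\ell$, the representation $H^i(X_{\bQ},\QQ_\ell(i/2))$ is thus crystalline with all weights zero. It is therefore unramified at $\ell$, hence everywhere, and trivial by Minkowski's Theorem.
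\end{proof}

\begin{theorem}\label{eleven}
Assume GRH. Then the semisimplification of $V^{11}_\ell$ is a sum of copies of $\rho_{\Delta,\ell}$.
\end{theorem}

\begin{proof}
By the Chebotarev Density Theorem, it suffices to treat $\ell=5$. A character that is unramified outside $\ell$ and crystalline at $\ell$ is a power of the $\ell$-adic cyclotomic character. So by purity, no $V^{11}_\ell\otimes\bQ_\ell$ has a constituent of dimension one. According to Theorems \ref{pro-2 image} and \ref{classification}, the only possible constituents for $\ell=2$ are $\rho_{\Delta,2}$ and one further representation of dimension two.

Write $\rho=\rho_{\Delta,5}\otimes\bQ_5$, and let $W$ be the sum of $\rho$ and the semisimplification of $V^{11}_5\otimes\bQ_5$. By independence of $\ell$, almost all Frobenius elements have at most four distinct eigenvalues on $W$. The same then holds for all elements in the Zariski closure of the Galois image. This algebraic group is reductive. It is also connected, because its component group gives a crystalline representation with finite image, which is unramified everywhere. Hence a maximal torus has at most four distinct weights on $W$.

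The image of $\rho$ is Zariski dense in $\operatorname{GL}_2$, see \cite{Se73}. So the Lie algebra of our group takes the form $\mathfrak{sl}_2\times\mathfrak h\times\mathfrak z$, where $\mathfrak z$ is the center, and the semisimple factor $\mathfrak h$ acts trivially on $\rho$. Let $V$ be an irreducible constituent of $W$. On $\mathfrak{sl}_2\times\mathfrak h$ it has the form $\operatorname{Sym}^j\otimes V'$. Suppose $\dim V\geq3$. Since highest and lowest weight have multiplicity one, $V$ has at least three distinct weights, and thus shares one with $\rho$. Consequently $j$ is odd, zero is a weight of $V'$, and $\mathfrak z$ acts on $V$ as it does on $\rho$. If $V'$ were non-trivial, $V$ would have at least six distinct weights. So $V'$ is trivial and $j=3$, which means $V=\operatorname{Sym}^3(\rho)\otimes\det(\rho)^{-1}$. But this has the Hodge--Tate weight $-11$, a contradiction.

Hence $\dim V=2$. By purity, its determinant is the eleventh power of the cyclotomic character. So $V$ is odd, with distinct Hodge--Tate weights $a<11-a$, where $a\geq 0$. The Fontaine--Mazur Conjecture is known for odd two-dimensional $5$-adic representations with distinct weights, by work of Skinner--Wiles, Khare--Wintenberger, Kisin, Emerton, Pan and others (see \cite{Pa}, Theorem 1.0.4). Thus $V$ is a Tate twist of the representation attached to a cuspidal newform of weight $12-2a$. By local-global compatibility, this form has level one. The only possibility is $a=0$ and the form $\Delta$.
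\end{proof}

In both proofs, GRH serves only to show that $V^i_2$ has pro-$2$ image. So the two theorems hold unconditionally if the Galois group acts on $H^i(X_{\bQ},\FF_2)$ through a $2$-group. We close with the consequences in small dimension:

\begin{corollary}\label{small dimension}
Assume GRH, and suppose that $X$ is connected, of relative dimension $1\leq n\leq10$. Then the following holds:
\begin{enumerate}
\item For every prime power $q$ we have $|X(\FF_q)|=\sum_jb_{2j}q^j$, where the $b_i$ are the Betti numbers of $X_\CC$.
\item The canonical sheaf of $X_\QQ$ has no non-zero section. In particular, $X_\QQ$ is not a Calabi--Yau variety.
\item Every connected finite \'etale covering of $X$ is trivial.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{tate} applies in all degrees. This gives (1) via the Lefschetz Trace Formula, and (2) because $h^{n,0}=0$. By Stein factorization and Minkowski's Theorem, $X_\QQ$ is geometrically connected, so its structure sheaf has Euler characteristic one. The same holds for every connected finite \'etale covering of $X$. Since this Euler characteristic is multiplied by the degree of the covering, (3) follows.
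\end{proof}

\end{document}
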